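\documentclass[10pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bfS}{\mathbf{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\Om}{\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\diag}{diag}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Volume preserving flows by higher order mean curvatures]{Volume preserving flows by higher order mean curvatures in Lorentzian manifolds}
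\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a globally hyperbolic spacetime of dimension $n+1$ with a compact Cauchy hypersurface, and let $F$ be one of the roots $\si_k=H_k^{1/k}$, $1\le k\le n$, or a curvature function of class $(K^*)$. We prove that, between barriers, the volume preserving flow by any increasing concave function of $F$ exists for all times and converges exponentially to a hypersurface of constant $F$-curvature. This extends a theorem of Makowski to the range $3\le k\le n-1$, removes his assumption that a strictly convex function exists, and weakens the curvature condition on $N$. The main step is a curvature estimate for admissible spacelike hypersurfaces which holds for all $k$ and $n$. It rests on a two-point maximum principle that controls the oscillation of the normal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

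We prove convergence of the curvature flow
\begin{equation}\label{flow}
\begin{split}
\dot x&=(\Phi(F)-f)\,\nu,\\
x(0)&=x_0,
\end{split}
\end{equation}
in a spatially closed spacetime $N$, for a class of curvature functions $F$ that contains the roots $\si_k=H_k^{1/k}$ of all elementary symmetric polynomials. Here $x_0$ embeds a compact, connected, spacelike hypersurface $M_0$ of class $C^{m+2,\alpha}$, $m\ge2$, $0<\alpha<1$, and $\nu$ is the past directed normal of the flow hypersurface $M_t$. The function $F\in C^{m,\alpha}(\Gamma)$ is defined on a cone $\Gamma\subset\bbr^n$, and $M_0$ is \emph{admissible}: its principal curvatures lie in $\Gamma$. The function $\Phi\in C^{m,\alpha}((0,\infty))$ is subject only to
\begin{equation}\label{Phi}
\Phi'>0,\qquad \Phi''\le0 .
\end{equation}
The global term is
\begin{equation}\label{global}
f=f_l(t)=\frac{\int_{M_t}H_l\,\Phi(F)\,d\mu_t}{\int_{M_t}H_l\,d\mu_t},
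\end{equation}
where $H_0=1$, and $l$ is any index with $\Gamma\subset\Gamma_l=\{H_1>0,\dots,H_l>0\}$, $\Gamma_0=\bbr^n$.

The ambient space $N$ is a smooth, connected, globally hyperbolic Lorentzian manifold of dimension $n+1\ge3$ with a compact Cauchy hypersurface $\calS_0$. We write $N=I\times\calS_0$ with a future directed time function $x^0$ and
\begin{equation}\label{metric}
d\bar s^2=e^{2\psi}\{-(dx^0)^2+\si_{ij}(x^0,x)\,dx^idx^j\}.
\end{equation}

The curvature functions are those of the class $(G)$ introduced in Definition \ref{classG}. It contains
\begin{itemize}
\item $F=\si_k$ on $\Gamma=\Gamma_k$, for every $1\le k\le n$;
\item every $F\in(K^*)$ which is homogeneous of degree one, on the positive cone $\Gamma=\Gamma_+$.
\end{itemize}
The curvature condition on $N$ is adapted to the cone.

\begin{Definition}\label{GammaCC}
For a timelike unit vector $V$ let $\bar R_V$ be the quadratic form $W\mapsto\bar R_{\alpha\beta\gamma\delta}V^\alpha W^\beta V^\gamma W^\delta$ on $V^\perp$. We say that $N$ satisfies the \emph{$\Gamma$-convergence condition} if the eigenvalues of $\bar R_V$ lie in $\bar\Gamma$ for every $V$.
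\end{Definition}

For $\Gamma=\Gamma_1$ this is the timelike convergence condition. For $\Gamma=\Gamma_+$ it says that the timelike sectional curvatures are non-positive, and this implies the condition for all other cones.

Set $c_1=\min_{M_0}F$ and $c_2=\max_{M_0}F$.

\begin{Assumption}\label{barriers}
There are compact, connected, spacelike, admissible $C^2$-hypersurfaces $\Sigma_1$ and $\Sigma_2$, the past and the future barrier, with $F_{|\Sigma_1}\le c_1$ and $F_{|\Sigma_2}\ge c_2$.
\end{Assumption}

\begin{Theorem}\label{main}
Let $(F,\Gamma)$ be of class $(G)$, let $N$ satisfy the $\Gamma$-convergence condition, and let Assumption \ref{barriers} hold. Then the flow \eqref{flow} with $f=f_l$ has a unique solution for $0\le t<\infty$. The hypersurfaces $M_t=\graph u(t,\cdot)$ are of class $C^{m+2,\alpha}$ and converge exponentially in $C^{m+2}$ to a compact, connected, spacelike, admissible hypersurface of class $C^{m+2,\alpha}$. The limit is a strictly stable solution of
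\[
F=c_\infty,\qquad c_\infty=\lim_{t\to\infty}\Phi^{-1}(f_l(t)).
\]
If $M_0$, $F$ and $\Phi$ are smooth, the convergence is exponential in $C^\infty$.

The flow preserves the enclosed volume if $l=0$, the area if $l=1$, and the mixed volume $\int_{M_t}H_{l-1}\,d\mu_t$ if $l\ge2$ and $N$ is flat.
\end{Theorem}

The closest earlier result is due to Makowski \cite[Theorem 1.3]{Mak}, who continued the work of Ecker and Huisken \cite{EH} on the mean curvature. He obtains this conclusion for $F=H$, for $F=\si_2$ with $\Phi(r)=r$ or $-r^{-1}$, and for $F\in(K^*)$ with $\Phi=\log$. For $F\ne H$ he assumes, besides the barriers, that the timelike sectional curvatures are non-positive and that there is a strictly convex function between the barriers. Theorem \ref{main} improves this in four ways.
\begin{enumerate}
\item It covers $\si_k$ for $3\le k\le n-1$, in all dimensions and for all admissible initial hypersurfaces.
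\item No strictly convex function is required.
\item The sectional curvature condition is replaced by the $\Gamma$-convergence condition.
\item Every $\Phi$ with \eqref{Phi} is allowed.
\end{enumerate}
Section \ref{sec:ex} shows that (2) and (3) admit new spacetimes already for $k=2$. The barriers are the same as in \cite{Mak}. The only case of \cite[Theorem 1.3]{Mak} not contained in Theorem \ref{main} is $F=H$ with an initial mean curvature that is not everywhere positive, and to this case we add nothing.

The main step is the following estimate, which needs no curvature condition on $N$ and allows a general forcing term. For a spacelike graph we write $\tilde v=(1-\si^{ij}u_iu_j)^{-1/2}$.

\begin{Theorem}\label{curv}
Let $(F,\Gamma)$ be of class $(G)$ and let $\bar\Om\subset N$ be compact. Let $M_t$, $0\le t<T^*\le\infty$, be compact, connected, spacelike, admissible hypersurfaces which solve \eqref{flow} with $f=f(t,x,\nu)$ and satisfy
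\begin{equation}\label{hyp}
M_t\subset\bar\Om,\qquad \tilde v\le v_0,\qquad 0<c_1\le F\le c_2 .
\end{equation}
Suppose that $f$ and its derivatives in $(x,\nu)$ up to order two are bounded for $x\in\bar\Om$, $\tilde v\le v_0$. Suppose also that $\bar\Om$ carries a $\Gamma$-convex function in the sense of Definition \ref{Gconvex}, for instance a strictly convex function. Then the principal curvatures of $M_t$ are bounded by a constant depending only on these data and on $M_0$.

For a stationary solution, that is, for a $C^4$-solution of $F=f(x,\nu)$ satisfying \eqref{hyp}, the constant depends on the data alone.
\end{Theorem}

Let us describe the background. In Euclidean and hyperbolic space, volume preserving flows by $\si_k$ have been studied under convexity assumptions, see \cite{McCoy,AW,ACW}. In a Lorentzian manifold the evolution equation of the largest principal curvature $\kappa_n$ contains a term of order $\kappa_n^2$ with the unfavourable sign, even if $f$ is constant. Gerhardt dealt with this term for the class $(K^*)$ in \cite{Ger00} and for $\si_2$ in \cite{Ger03}, see also Urbas \cite{Urb} and Enz \cite{Enz}. In Minkowski space Ren and Wang treated $k=n-1$ and $k=n-2$ in \cite{RW1,RW2}, and they list $2<k<n-2$ as open.

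The same term occurs in the Euclidean equation $H_k=f(x,\nu)$. There, curvature estimates are known for $k=2$ and for convex or semi-convex solutions \cite{GRW,Lu}. Recently they were proved for $k\ge n/2$ by Yan \cite{Yan} and independently for $k>n/2$ by Yang \cite{Yang}. For constant $H_k$ in hyperbolic space see Mei and Yan \cite{MY}. The estimates of \cite{RW1,RW2,Yan,Yang} depend on refined concavity inequalities for $H_k$. We know of no earlier estimate like Theorem \ref{curv} for $3\le k<n/2$, even for constant $f$. Our proof uses the Lorentzian signature, and we make no claim about the Euclidean equation.

We use only the ordinary concavity of $F$. Before estimating the curvature, we show that short chords of $M_t$ make a uniformly small angle with $M_t$ (Proposition \ref{twopoint}). It follows that $\nu$ stays close to a vector field $V$ with controlled derivatives. Since $\ip\nu V$ has small oscillation, a very steep function of it can be added to $\log\kappa_n$, and this absorbs the bad term.

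Several ingredients are borrowed. The two-point function is modelled on the non-collapsing estimates of Andrews \cite{And} and Andrews, Langford and McCoy \cite{ALM}, and on Brendle's version in curved spaces \cite{Bre}. The modulus with a small exponent is in the spirit of Ishii and Lions \cite{IL}, and the resulting statement resembles Caffarelli's $C^{1,\alpha}$-estimate for the Monge--Amp\`ere equation \cite{Caf}. Other multi-point arguments were recently used for interior estimates for $\si_2$, see \cite{HLT,QY}. In Section \ref{sec:curv} the third order terms are split as in \cite{CW,SUW}, with a weight as in \cite{HMW}. The bounds for $F$, the gradient bound, the higher order estimates and the convergence argument follow \cite{Mak}.

\section{Notation and Definitions}

We use the conventions of \cite{GerCP,Mak}. Ambient quantities carry a bar, and
$\bar R(U,V)=[\bar\nabla_U,\bar\nabla_V]-\bar\nabla_{[U,V]}$, so that $\bar R_V(W,W)=\ip{\bar R(W,V)V}{W}$. Sizes of ambient tensors are measured with a fixed Riemannian metric on $N$. For a spacelike hypersurface with second fundamental form $h$ and Weingarten map $A$ we have
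\begin{equation}\label{structure}
x_{;ij}=h_{ij}\nu,\qquad \bar\nabla_U\nu=AU,\qquad (\nabla_UA)V-(\nabla_VA)U=\bar R(U,V)\nu .
\end{equation}
The principal curvatures are ordered as $\kappa_1\le\dots\le\kappa_n$.

Let $\bfS_\Gamma$ be the set of symmetric matrices with eigenvalues in $\Gamma$. A symmetric function $F$ on $\Gamma$ is also regarded as a function on $\bfS_\Gamma$. We write $F^{ij}=\partial F/\partial h_{ij}$ and $F_i=\partial F/\partial\kappa_i$, while $F_{;i}$ is a covariant derivative. Finally $a^+=\max(a,0)$.

\begin{Definition}\label{classG}
Let $\Gamma\ne\bbr^n$ be an open, convex, symmetric cone containing $\Gamma_+$. Let $F\in C^{2,\alpha}(\Gamma)\cap C^0(\bar\Gamma)$ be symmetric, concave and homogeneous of degree one, with $F>0$ and $F_i>0$ in $\Gamma$ and $F=0$ on $\partial\Gamma$. We say that $(F,\Gamma)$ is of \emph{class $(G)$} if there is $\eps_0>0$ such that
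\begin{equation}\label{G}
F^{ij}(A)\,\xi_i\xi_j\ge\eps_0\,\frac{F(A)}{F(A)+A(\xi,\xi)^+}\qquad\text{for all }A\in\bfS_\Gamma,\ |\xi|=1 .
\end{equation}
\end{Definition}

We recall some standard facts, see \cite[Chapter 2]{GerCP}. The set $\bfS_\Gamma$ is an open convex cone on which $F$ is concave. Together with the homogeneity this gives, for $A\in\bfS_\Gamma$ and $B\in\bar\bfS_\Gamma$,
\begin{equation}\label{garding}
F^{ij}(A)A_{ij}=F(A),\qquad F^{ij}(A)B_{ij}\ge F(B)\ge0,\qquad F(A+B)\ge F(A).
\end{equation}
Moreover $F_1\ge\dots\ge F_n$, and at a diagonal matrix
\begin{equation}\label{second}
F^{kl,rs}\eta_{kl}\eta_{rs}\le-2\sum_{i:\,\kappa_i<\kappa_n}\frac{F_i-F_n}{\kappa_n-\kappa_i}\,\eta_{ni}^2
\end{equation}
for symmetric $\eta$. Taking $B$ or $A$ to be the identity in \eqref{garding}, we find $\sum_iF_i\ge F(1,\dots,1)$ and $F\le F(1,\dots,1)H/n$. In particular $H>0$, $|\kappa_i|\le n\kappa_n$ and $F\le C\kappa_n$. Hence \eqref{G}, applied to the last eigenvector, yields
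\begin{equation}\label{Elower}
\sum_iF_i\kappa_i^2\ge F_n\kappa_n^2\ge\eps_1F\kappa_n\ge\eps_2F^2
\end{equation}
with positive constants $\eps_1,\eps_2$.

A symmetric, strictly monotone, homogeneous function $F$ on $\Gamma_+$ which vanishes on $\partial\Gamma_+$ belongs to Gerhardt's class $(K^*)$ if
\begin{equation}\label{Kstar}
F^{ij,kl}\eta_{ij}\eta_{kl}\le F^{-1}(F^{ij}\eta_{ij})^2-F^{ik}\tilde h^{jl}\eta_{ij}\eta_{kl},
\qquad \sum_iF_i\kappa_i^2\ge\eps_0FH,
\end{equation}
for some $\eps_0>0$, where $\tilde h=h^{-1}$.

\begin{Lemma}
The pairs $(\si_k,\Gamma_k)$, $1\le k\le n$, are of class $(G)$. So is $(F,\Gamma_+)$ if $F\in(K^*)$ is homogeneous of degree one.
\end{Lemma}

\begin{proof}
Only \eqref{G} is not standard; for the concavity in the second case see \cite[Lemma 2.2.14]{GerCP}.

The case $k=1$ is trivial. Let $k\ge2$ and normalize $H_k(A)=1$. Let $a=A(\xi,\xi)$, let $A'$ be the restriction of the form $A$ to $\xi^\perp$, and let $D=H_{k-1}(A')$. Then $F^{ij}\xi_i\xi_j=D/k$. The matrix $\diag(a,A')$ is the mean of $A$ and its reflection in $\xi^\perp$. So it lies in $\bfS_{\Gamma_k}$, and by concavity
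\[
1\le H_k(\diag(a,A'))=aD+H_k(A').
\]
The eigenvalues of $A'$ lie in $\Gamma_{k-1}$. Thus either $H_k(A')\le0$, or Maclaurin's inequality applies, and in both cases $H_k(A')\le CD^{k/(k-1)}$. Therefore $D\ge1$ or $1\le(a^++C)D$, which proves \eqref{G}.

Let $F\in(K^*)$ and $g_i=\kappa_iF_i/F$, where for the moment the $\kappa_i$ are not ordered. Then $g_i>0$ and $\sum_ig_i=1$. The first inequality in \eqref{Kstar} gives $\partial g_i/\partial\kappa_i\le0$. The second gives $\eps_0\kappa_i\le g_i\kappa_i+\sum_{j\ne i}\kappa_j$. Letting $\kappa_i\to\infty$ we see that $g_i\ge\eps_0$ everywhere. Hence $F^{ij}\xi_i\xi_j\ge\eps_0FA^{-1}(\xi,\xi)\ge\eps_0F/A(\xi,\xi)$.
\end{proof}

Apart from \eqref{Elower}, condition \eqref{G} will be used in the following form.

\begin{Lemma}\label{rankone}
Let $(F,\Gamma)$ be of class $(G)$, $Y\in\bfS_\Gamma$, $|e|=1$ and $T\ge0$. If $F(Y)\ge b_1>0$ and $F(Y+Te\otimes e)\le b_2$, then
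\[
T\le(b_2/b_1)^{1/\eps_0}\,\bigl(b_2+Y(e,e)^+\bigr).
\]
\end{Lemma}

\begin{proof}
For $0\le\tau\le T$ we have $\frac d{d\tau}\log F(Y+\tau e\otimes e)\ge\eps_0/(b_2+Y(e,e)^++\tau)$. Integrate.
\end{proof}

The next notion replaces strict convexity.

\begin{Definition}\label{Gconvex}
Let $\bar\Om\subset N$ be compact and let $v_0\ge1$ be given. A function $\chi\in C^0(\bar\Om)$ is \emph{$\Gamma$-convex} if there are constants $c_0,C>0$ with the following property. At each $p\in\bar\Om$ the function $\chi$ is touched from below by a local $C^2$-function $\tilde\chi$ such that $|d\tilde\chi(p)|\le C$ and
\[
(\bar\nabla^2\tilde\chi-c_0\bar g)_{|\Pi}\in\bar\bfS_\Gamma
\]
for every spacelike hyperplane $\Pi\subset T_pN$ with $\tilde v\le v_0$. We call $\tilde\chi$ a support function at $p$.
\end{Definition}

\section{Evolution equations}\label{sec:ev}

A compact, connected, spacelike hypersurface is a graph over $\calS_0$, see \cite[Lemma 3.1]{Mak}. In local coordinates
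\begin{equation}\label{graph}
\nu=-e^{-\psi}\tilde v\,(1,\si^{ij}u_j),\qquad h_{ij}=-e^{\psi}\tilde v\,u_{,ij}+b_{ij}(x,u,Du)
\end{equation}
with smooth $b_{ij}$, and \eqref{flow} is equivalent to
\begin{equation}\label{scalar}
\frac{\partial u}{\partial t}=-e^{-\psi}\tilde v^{-1}(\Phi-f),\qquad \Phi=\Phi(F).
\end{equation}
For $f=f_l$ and admissible initial data of class $C^{4,\alpha}$, this equation has a unique solution in the parabolic H\"older space $H^{4+\alpha,\frac{4+\alpha}2}$ for a short time. This is shown in \cite[Section 11]{Mak}, where the operator enters only through its regularity and its ellipticity on the open set of admissible graphs. We denote by $[0,T^*)$ the maximal interval on which the solution exists and is spacelike and admissible. Solutions in Theorem \ref{curv} are understood to have the same regularity.

Put
\[
E=\Phi'F^{ij}h_{ik}h^k_j,\qquad \calT=\Phi'F^{ij}g_{ij}.
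\]
By \cite[Sections 2.3, 2.4]{GerCP}, see also \cite[Lemma 3.3]{Mak},
\begin{align}
\dot\nu&=\nabla(\Phi-f),\label{evnu}\\
\dot h^j_i-\Phi'F^{kl}h^j_{i;kl}&=-Eh_i^j+(\Phi'F-\Phi+f)h_i^kh_k^j-f_{;i}{}^{j}\label{evh}\\
&\quad+\Phi'F^{kl,rs}h_{kl;i}h_{rs;}{}^{j}+\Phi''F_{;i}F_{;}{}^{j}+\mathcal R_i^j .\notag
\end{align}
Here $\mathcal R$ collects the terms containing $\bar R$ and $\bar\nabla\bar R$. If \eqref{hyp} holds and $f$ is bounded, then $\calT$ has a positive lower bound and $|\mathcal R|\le C\calT(1+|A|)$. If $f=f(t)$, we also have
\begin{equation}\label{evPhi}
\dot\Phi-\Phi'F^{ij}\Phi_{;ij}=-\bigl\{E+\Phi'F^{ij}\bar R_\nu(x_i,x_j)\bigr\}(\Phi-f).
\end{equation}

For $f=f(t,x,\nu)$, the gradient of $f$ with respect to the unit vector $\nu$ is a tangent vector $f_\nu^kx_k$ of $M_t$. We define
\[
\calL=\frac d{dt}-\Phi'F^{ij}\nabla_i\nabla_j+f_\nu^k\nabla_k .
\]

\begin{Lemma}\label{evineq}
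Under the hypotheses of Theorem \ref{curv} the following holds.
\begin{enumerate}
\item[(i)] In an orthonormal principal frame, at a point where $\kappa_n\ge1$,
\[
\calL h^n_n\le C\kappa_n^2+C\calT\kappa_n+\Phi'F^{kl,rs}h_{kl;n}h_{rs;n}.
\]
\item[(ii)] A support function $\tilde\chi$ at $p\in M_t$ satisfies at $p$
\[
F^{ij}\tilde\chi_{;ij}\ge c_0F^{ij}g_{ij}-C,\qquad \calL\tilde\chi\le C-c_0\calT .
\]
\item[(iii)] Let $V$ be a time dependent, past directed, timelike unit vector field defined near $M_t$. Suppose that $V$, $\partial_tV$, $\bar\nabla V$ and $\bar\nabla^2V$ are bounded on $M_t$, uniformly in $t$. Then $\hat v=-\ip\nu V\ge1$ satisfies
\[
\calL\hat v\le-\tfrac12E+C_V\calT .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) The chain rule and the Codazzi equation give $f_{;nn}=f_\nu^kh_{nn;k}+O(\kappa_n^2)$. Insert this in \eqref{evh} and use $\Phi''\le0$.

(ii) We have $\tilde\chi_{;ij}=\bar\nabla^2\tilde\chi(x_i,x_j)+h_{ij}\,d\tilde\chi(\nu)$. Now use \eqref{garding} and the boundedness of the speed.

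(iii) By \eqref{structure}, $\Phi'F^{ij}\nu_{;ij}=\nabla\Phi+E\nu+O(\calT)$. Also $\nabla f=f_\nu^k\nu_{;k}+O(1)$. So \eqref{evnu} gives $\calL\nu=-E\nu+O(\calT)$. Since $F^{ij}h_{ij}=F$, we have $\calL V=O(\calT)$. The mixed term $2\Phi'F^{ij}\ip{\nu_{;i}}{V_{;j}}$ is $O(\sqrt{E\calT})$. Thus $\calL\hat v\le-E\hat v+C_V(\calT+\sqrt{E\calT})$.
\end{proof}

\section{Height estimates and volume preservation of the flow}

In this section the hypotheses of Theorem \ref{main} are in force.

Under a variation with velocity $(\Phi-f)\nu$, the enclosed volume changes at the rate $-\int(\Phi-f)\,d\mu_t$. If $l=1$, or if $l\ge2$ and $N$ is flat, then $\int H_{l-1}\,d\mu_t$ changes at the rate $l\int(\Phi-f)H_l\,d\mu_t$, see \cite[Lemma 4.1]{Mak}. These rates vanish for $f=f_0$ and $f=f_l$ respectively. This proves the last statement of Theorem \ref{main}.

The next lemma is the argument of \cite[Lemmas 4.2, 8.2]{Mak}, under our weaker curvature condition.

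\begin{Lemma}\label{Fbounds}
We have $c_1\le F\le c_2$ on $M_t$. There are $C,\delta_0>0$ such that $|\Phi-f|\le Ce^{-\delta_0t}$ for $0\le t<T^*$.
\end{Lemma}

\begin{proof}
By \eqref{garding} and the $\Gamma$-convergence condition, $F^{ij}\bar R_\nu(x_i,x_j)\ge0$. By \eqref{Elower}, the expression in braces in \eqref{evPhi} is therefore at least $\eps_2\Phi'F^2>0$. Since $\min\Phi\le f\le\max\Phi$, the locally Lipschitz functions $\max_{M_t}\Phi$ and $-\min_{M_t}\Phi$ are non-increasing. This gives the bounds for $F$. So the expression in braces is at least some $\delta_0>0$, and for almost every $t$
\[
\frac d{dt}(\max\Phi-\min\Phi)\le-\delta_0(\max\Phi-f)-\delta_0(f-\min\Phi).
\]
Hence the oscillation of $\Phi$ decays exponentially.
\end{proof}

Both the height estimate and the $\Gamma$-convex function will come from support functions for the Lorentzian distance. This is Calabi's classical device; see \cite{GL} for its use in constructing barriers for the mean curvature.

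Let $\Sigma$ be a compact, connected, spacelike $C^2$-hypersurface and $\rho=d(\Sigma,\cdot)$. By global hyperbolicity $\rho$ is continuous, and every $p\in I^+(\Sigma)$ is the end point of a unit speed geodesic $\gamma:[0,L]\to N$ normal to $\Sigma$ with $L=\rho(p)$, see \cite[Chapter 14]{ON}. We identify the tangent spaces along $\gamma$ by parallel transport and write $W=W^\perp+W^0\dot\gamma$.

\begin{Lemma}\label{support}
Let $\phi$ be an affine function with $\phi(L)=1$. Then $\rho$ is touched from below at $p$ by a $C^2$-function $\tilde\rho$ with $d\tilde\rho(p)=-\ip{\dot\gamma}{\cdot}$ and
\[
\bar\nabla^2\tilde\rho(W,W)=\phi(0)^2h^\Sigma(W^\perp,W^\perp)+\int_0^L\bigl\{\phi^2\bar R_{\dot\gamma}(W^\perp,W^\perp)-\dot\phi^2\ip{W^\perp}{W^\perp}\bigr\}\,dr .
\]
\end{Lemma}

\begin{proof}
Near $\gamma(0)$, $\Sigma$ consists of the points $\exp_{\gamma(0)}(U+w(U)\dot\gamma)$, $U\perp\dot\gamma$, where $w\in C^2$ vanishes at $0$ together with its gradient. For small $W\in T_pN$ the curve
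\[
r\mapsto\exp_{\gamma(r)}\Bigl(\phi(r)W^\perp+\bigl[\tfrac rLW^0+(1-\tfrac rL)\,w(\phi(0)W^\perp)\bigr]\dot\gamma\Bigr)
\]
is timelike and joins $\Sigma$ to $\exp_pW$. Let $\tilde\rho(\exp_pW)$ be its length. The assertions are the formulas for the first and second variation of arc length.
\end{proof}

\begin{Lemma}\label{comparison}
Let $\graph u_1$ and $\graph u_2$ be spacelike, admissible $C^2$-hypersurfaces with $\max_{\graph u_1}F\le\min_{\graph u_2}F$. Then $u_1\le u_2$.
\end{Lemma}

\begin{proof}
Otherwise $\rho=d(\graph u_2,\cdot)$ attains a positive maximum $L$ on $\graph u_1$ at some point $p$. Apply Lemma \ref{support} with $\phi(0)=1+\eps$. The restriction of $\tilde\rho$ to $\graph u_1$ has a local maximum at $p$. Hence $\nu=-\dot\gamma$ at $p$, and the second fundamental forms $h^1$ at $p$ and $h^2$ at $\gamma(0)$ satisfy
\[
h^1\ge(1+\eps)^2h^2-\frac{\eps^2}Lg+\int_0^L\phi^2\bar R_{\dot\gamma}\,dr .
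\]
The integral lies in the convex cone $\bar\bfS_\Gamma$. For small $\eps>0$, \eqref{garding} gives $F(h^1)\ge(1+2\eps)F(h^2)-C\eps^2>F(h^2)$, a contradiction.
\end{proof}

Lemmas \ref{Fbounds} and \ref{comparison} imply the height estimate.

\begin{Proposition}\label{height}
The flow stays in the compact region $\bar\Om$ between $\Sigma_1$ and $\Sigma_2$.
\end{Proposition}

\begin{Proposition}\label{chi}
For every $v_0\ge1$ there is a $\Gamma$-convex function on $\bar\Om$.
\end{Proposition}

\begin{proof}
Let $\Sigma_1=\graph u_1$. For small $\eps>0$, $\Sigma=\graph(u_1-\eps)$ is spacelike and admissible, and $\bar\Om\subset I^+(\Sigma)$. We show that $\chi=e^{\Lambda\rho}$, $\rho=d(\Sigma,\cdot)$, is $\Gamma$-convex for large $\Lambda\ge1$.

Consider the pairs $(q,L)\in\Sigma\times[0,\infty)$ such that the future directed normal geodesic $\gamma$ from $q$ is defined on $[0,L]$ and $\gamma(L)\in\bar\Om$. They form a compact set. Indeed, $L\le\max_{\bar\Om}\rho$, and all these segments lie in the compact set $J^+(\Sigma)\cap J^-(\bar\Om)$. A future inextendible timelike geodesic has to leave this set, so a limit geodesic is defined up to and including the limit parameter. Consequently the set $\mathcal K$ of triples $(q,L,\Pi)$, where $\Pi\subset T_{\gamma(L)}N$ is a spacelike hyperplane with $\tilde v\le v_0$, is compact as well.

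For such a triple define a form on $T_{\gamma(L)}N$ by
\[
S(W,W)=h^\Sigma(W^\perp,W^\perp)+\int_0^L\bar R_{\dot\gamma}(W^\perp,W^\perp)\,dr .
\]
Its restriction to $\dot\gamma^\perp$ lies in $\bfS_\Gamma$. We claim that for large $\Lambda$ and small $c_0>0$
\begin{equation}\label{Sclaim}
\bigl(S+\Lambda\ip{\dot\gamma}{\cdot}^2-c_0\bar g\bigr)_{|\Pi}\in\bfS_\Gamma .
\end{equation}
This is clear if $\Pi=\dot\gamma^\perp$. Otherwise let $S'$ be the restriction of $S$ to the $(n-1)$-dimensional space $\Pi'=\Pi\cap\dot\gamma^\perp$. Averaging $S_{|\dot\gamma^\perp}$ with its reflection in $\Pi'$, we find $a\in\bbr$ with $\diag(S',a)\in\bfS_\Gamma$. Then $\diag(S'-2c_0\,\mathrm{id},a)\in\bfS_\Gamma$ for small $c_0$. Let $\eta\in\Pi$ be a unit vector orthogonal to $\Pi'$. Since $\ip\eta{\dot\gamma}\ne0$, the matrix of the form \eqref{Sclaim} with respect to $\Pi=\Pi'\oplus\bbr\eta$ dominates $\diag(S'-2c_0\,\mathrm{id},a)$ for large $\Lambda$. This proves the claim.

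Condition \eqref{Sclaim} is open in $\mathcal K$, and it persists when $\Lambda$ increases or $c_0$ decreases. So $\Lambda$ and $c_0$ can be chosen uniformly. Let $\tilde\rho$ be given by Lemma \ref{support} with $\phi=1$. The Hessian of $\tilde\chi=e^{\Lambda\tilde\rho}$ at $p$ is $\Lambda e^{\Lambda\rho}(S+\Lambda\ip{\dot\gamma}{\cdot}^2)$, and its gradient is bounded because $\mathcal K$ is compact. Thus $\tilde\chi$ is a support function.
\end{proof}

\section{Gradient estimates}

The bound for $\tilde v$ is known in the generality we need.

\begin{Proposition}[{\cite[Proposition 5.1]{Mak}}]\label{gradient}
Let $F$ be monotone, concave and homogeneous of degree one, let $\Phi$ satisfy \eqref{Phi}, and let $f=f(t)$ be bounded. If a solution of \eqref{flow} stays in a compact set and satisfies $0<c_1\le F\le c_2$, then $\tilde v$ is bounded uniformly in $t$.
\end{Proposition}

We now estimate the oscillation of the gradient. In the rest of this section and in the next one we assume only the hypotheses of Theorem \ref{curv}.

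Let $z=(u(x),x)$ and $y=(u(x'),x')$ be distinct points of $M_t$. We call $(z,y)$ a \emph{near pair} if the distance of $x$ and $x'$ in a fixed metric on $\calS_0$ is less than a small constant $r_0=r_0(\bar\Om,v_0)$. Then $X=\exp_z^{-1}y$ is defined, and in local coordinates
\begin{equation}\label{Xcoord}
X=\bigl(u(x')-u(x),\,x'-x\bigr)+O(|x'-x|^2).
\end{equation}
Since $\tilde v\le v_0$, the vector $X$ is spacelike, and its length is comparable to $|x'-x|$. We put
\[
s=\ip XX^{1/2},\qquad \xi=X/s,\qquad Z=-\ip X{\nu(z)} .
\]
Then $\xi$ is bounded, and $|Z|\le\vartheta_1s$ with $\vartheta_1=\vartheta_1(\bar\Om,v_0)$. We identify $T_yN$ with $T_zN$ by parallel transport along the geodesic from $z$ to $y$.

\begin{Lemma}\label{expansion}
Let $z(\tau)$, $y(\tau)$ be $C^2$-curves in $N$ which form a near pair at $\tau=0$. Denote covariant derivatives at $\tau=0$ by primes, and let $a=z'$, $b=y'$. Then
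\begin{align}
X'&=J_2b-J_1a,\label{X1}\\
X''&=J_2y''-J_1z''-\bar R(X,a)a+O\bigl(s^2|a|^2+s|a||X'|+s|X'|^2\bigr),\label{X2}
\end{align}
where the linear maps $J_1,J_2=\mathrm{id}+O(s^2)$ depend only on $z(0)$ and $y(0)$.
\end{Lemma}

\begin{proof}
Let $c(r,\tau)=\exp_{z(\tau)}(rX(\tau))$. The Jacobi field $\partial_\tau c$ has initial value $a$, initial derivative $X'$ and value $b$ at $r=1$. The coefficients of the Jacobi equation are $O(s^2)$. This gives \eqref{X1}.

By the chain rule $X''=J_2y''-J_1z''+Q(a,X')$, where $Q$ is a quadratic form in the pair $(a,X')$ which depends smoothly on $(z,y)$, also across the diagonal. If $z(0)=y(0)$ and both curves are geodesics, then $X=\tau(b-a)+O(\tau^3)$ in normal coordinates, and so $X''=0$. Hence $Q$ vanishes on the diagonal, and its coefficients are $O(s)$.

It remains to compute $Q(a,0)$. Let $z$ be a geodesic and let $X$ be parallel along $z$, so that $Q(a,0)=-J_2y''$. The field $U(r)=\bar\nabla_\tau\partial_\tau c\,(r,0)$ satisfies $U(0)=0$ and
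\[
\bar\nabla_rU(0)=X''+\bar R(X,a)a=\bar R(X,a)a .
\]
It is a smooth function of $rX$ and is quadratic in $a$. Therefore $y''=U(1)=\bar R(X,a)a+O(s^2|a|^2)$.
\end{proof}

\begin{Proposition}\label{twopoint}
For every $0<\delta<1$ there is $s_0>0$ such that
\[
Z\le2\delta s
\]
for all $0\le t<T^*$ and all near pairs in $M_t$ with $s\le s_0$. The constant $s_0$ depends only on $\delta$, the data and $M_0$. For stationary solutions it does not depend on $M_0$.
\end{Proposition}

\begin{proof}
\emph{Step 1: The test function.} We may assume that the $\Gamma$-convex function $\chi$ is non-negative. Choose $C_0=C_0(\bar\Om,v_0)$ such that
\begin{equation}\label{C0}
|\ip{\bar R(\nu,a)a}{\nu}|+2|\ip{\bar R(\xi,a)a}{\xi}|\le C_0
\end{equation}
for all near pairs and all unit vectors $a\in T_zM_t$. Set
\[
\lambda=\frac{C_0+1}{c_0},\qquad \vartheta_0=\delta e^{-\lambda\max\chi},\qquad K=1+\frac{\vartheta_1}{\vartheta_0}.
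\]
With small constants $\beta,s_1\in(0,1)$ define, for near pairs with $s\le s_1$,
\[
\varphi(s)=s\Bigl(1+K\Bigl(\frac s{s_1}\Bigr)^{\beta}\Bigr),\qquad w=\frac{Z\,e^{\lambda\chi(z)}}{\varphi(s)} .
\]
We take $s_1$ so small that the base points of these pairs have distance less than $r_0/2$. We shall prove $w<\delta$. The proposition then follows with $s_0=s_1K^{-1/\beta}$.

For $s=s_1$ we have $w<\delta$ by the choice of $K$. On a compact time interval $|Z|/s^2$ is bounded, so $w\to0$ uniformly as $s\to0$. For the same reason $w<\delta$ at $t=0$, if $s_1$ is small depending on $M_0$. If the claim fails, then the maximum $w_0\ge\delta$ of $w$ over some compact time interval starting at $0$ is attained at a time $t_0>0$ and at a pair $(z,y)$ with $0<s<s_1$. For a stationary solution we simply maximize over all pairs, and no condition at $t=0$ is needed.

Let $\tilde\chi$ be a support function at $z$ and $\Theta=w_0e^{-\lambda\tilde\chi}$. The function
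\[
\Psi=Z-\Theta(z)\varphi(s)
\]
vanishes at the maximum point and is non-positive nearby for $t\le t_0$. At this point
\begin{equation}\label{Zs}
\vartheta_0s\le Z\le\vartheta_1s .
\end{equation}
From now on, $C$ and the constants in $O(\cdot)$ may depend on the data and on $\delta$, but not on $\beta$, $s_1$ or the solution.

\emph{Step 2: The first variation.} Write
\[
\xi=\cosh\theta\;e+\sinh\theta\;\nu,\qquad \gamma=\cosh\theta,
\]
with a unit vector $e\in T_zM_{t_0}$. Then $\sinh\theta=Z/s$, and $X=X^\top+Z\nu$ with $X^\top=s\gamma e$. By \eqref{Zs}, $C^{-1}\le\gamma-1\le C$. We have $s\varphi'=(1+\beta')\varphi$ with $0\le\beta'\le\beta$, and $0\le s^2\varphi''\le2\beta\varphi$. Since $\Theta\varphi=Z$, it follows that
\begin{equation}\label{mu}
\mu:=\Theta\varphi'=(1+\beta')\frac Zs,\qquad 0\le\Theta\varphi''\le\frac{2\beta Z}{s^2}.
\end{equation}
The vector $\zeta=\nu+\mu\xi$ is timelike and past directed, and
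\[
|\zeta|^2:=-\ip\zeta\zeta=1+(1-\beta'^2)\sinh^2\theta,\qquad
\zeta=\gamma(\sinh\theta\;e+\cosh\theta\;\nu)+O(\beta).
\]
Let $B$ be the boost in the plane spanned by $e$ and $\nu$ which maps $\nu$ to $\zeta/|\zeta|$, extended by the identity on the orthogonal complement. Then $\hat e:=Be$ lies in this plane, and $\hat e=\xi+O(\beta)$.

Move $z$ and $y$ along geodesics of $M_{t_0}$ with initial velocities $a$ and $b$. Then
\begin{equation}\label{Psi1}
0=\Psi'=-\ip{X'}\zeta-\ip X{Aa}+\lambda Z\,d\tilde\chi(a).
\end{equation}
For $a=0$, \eqref{X1} and \eqref{Psi1} show that $\nu(y)=\zeta/|\zeta|+O(s^2)$. Hence there is a linear isometry
\[
\iota:T_zM_{t_0}\to T_yM_{t_0},\qquad \iota=B+O(s^2).
\]
Moreover, for small $s_1$,
\[
\mu_1:=-\ip{J_1\nu}\zeta=O(1),\qquad \mu_2:=-\ip{J_2\nu(y)}\zeta\in[\tfrac12,C].
\]

Let $x_1,\dots,x_n$ be an orthonormal principal frame at $z$. Until Step 4 there is no summation over $i$. Put
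\[
p_i=\lambda\,d\tilde\chi(x_i)=O(1),\qquad q_i=\frac{\ip e{x_i}}s,\qquad \calE_i=(\beta+s)(1+q_i^2+\kappa_i^2).
\]
For $a=x_i$ and $b=0$, equation \eqref{Psi1} reads
\begin{equation}\label{crit}
\gamma s^2\kappa_iq_i=Z\bigl((1+\beta')\gamma q_i+p_i\bigr)+O(s^2).
\end{equation}
We draw two conclusions. First, the right-hand side is bounded, so $s|Ae|\le C$. Second, multiplying \eqref{crit} by $p_i/Z$ and using \eqref{Zs}, we get
\begin{equation}\label{pq}
\gamma p_iq_i=-p_i^2+O(\calE_i).
\end{equation}

Now let $z$ and $y$ move with the flow. The speed is bounded, so \eqref{X1} and \eqref{evnu} give
\[
0\le\dot\Psi=-\nabla_{X^\top}(\Phi-f)+O(1).
\]
Here $\nabla_{X^\top}f=O(s+s|Ae|)=O(1)$. Therefore
\begin{equation}\label{time}
\nabla_{X^\top}F\le C .
\end{equation}

\emph{Step 3: The second variation.} For the geodesic variations of Step 2, with $p=\lambda\,d\tilde\chi(a)$,
\begin{equation}\label{Psi2}
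\begin{split}
0\ge\Psi''={}&-\ip{X''}\zeta-\ip X{\nu''}-2\ip{X'}{Aa}-\frac\mu s\bigl(\ip{X'}{X'}-\ip{X'}\xi^2\bigr)\\
&-\Theta\varphi''\ip{X'}\xi^2+2\mu p\ip{X'}\xi+Z\bigl(\lambda\nabla^2\tilde\chi(a,a)-p^2\bigr).
\end{split}
\end{equation}
To compensate for the term $-Zp^2$ we compose $\iota$ with a small rotation. Let $P=\exp(sS)$, where $S$ is the skew-symmetric endomorphism of $T_zM_{t_0}$ given by
\[
Sa=\lambda\,d\tilde\chi(a)\,e-\lambda\ip ea\,\nabla\tilde\chi .
\]
Let $Y$ be the pull-back of the second fundamental form at $y$ by the isometry $\iota P$. Then
\begin{equation}\label{Y}
Y\in\bfS_\Gamma,\qquad F(Y)\ge c_1 .
\end{equation}

First take $a=0$ and $b=\iota Pe$. Then $X'=\xi+O(\beta+s)$, and $-\ip{X''}\zeta=\mu_2Y(e,e)+O(s)$ by \eqref{X2}. So \eqref{mu} and \eqref{Psi2} yield
\begin{equation}\label{Yee}
Y(e,e)\le C\,\frac{\beta+s}s .
\end{equation}

Next take $a=x_i$ and $b=\iota Px_i$. We have $Px_i=x_i+sp_ie+O(s^2(1+|q_i|))$ and $Bx_i=x_i+sq_i(\hat e-e)$. Hence
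\begin{equation}\label{Xi}
X'=sU_i+O\bigl(s^2(1+|q_i|)\bigr),\qquad U_i=(q_i+p_i)\hat e-q_ie .
\end{equation}
We evaluate the terms of \eqref{Psi2}, writing $\equiv$ for equality up to $O(Z\calE_i)$. By \eqref{Zs} this is the same as $O(s\calE_i)$.

Since $z''=\kappa_i\nu$ and $y''=Y_{ii}\nu(y)$, \eqref{X2} gives
\[
-\ip{X''}\zeta\equiv\mu_2Y_{ii}-\mu_1\kappa_i+\ip{\bar R(X,x_i)x_i}{\nu+\mu\xi}.
\]
Since $\nu''=(\nabla_{x_i}A)x_i+\kappa_i^2\nu$, the Codazzi equation \eqref{structure} gives
\[
-\ip X{\nu''}=-(\nabla_{X^\top}h)_{ii}-\ip{\bar R(X^\top,x_i)x_i}\nu+Z\kappa_i^2 .
\]
The two curvature terms add up to
\[
Z\ip{\bar R(\nu,x_i)x_i}\nu+(1+\beta')Z\ip{\bar R(\xi,x_i)x_i}\xi\ge-C_0Z .
\]
As $U_i$ lies in the plane spanned by $e$ and $\nu$, we have $\ip{U_i}{x_i}=sq_i\ip{U_i}e$. With \eqref{Xi} and \eqref{crit} we obtain
\[
-2\kappa_i\ip{X'}{x_i}\equiv-2s^2\kappa_iq_i\ip{U_i}e\equiv-2Z\Bigl(q_i+\frac{p_i}\gamma\Bigr)\bigl((\gamma-1)q_i+\gamma p_i\bigr).
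\]
In the remaining terms we may replace $X'$ by $s((q_i+p_i)\xi-q_ie)$. Using $\ip e\xi=\gamma$ and \eqref{mu}, we find
\begin{align*}
-\frac\mu s\bigl(\ip{X'}{X'}-\ip{X'}\xi^2\bigr)&\equiv Z(\gamma^2-1)q_i^2,\\
-\Theta\varphi''\ip{X'}\xi^2&\equiv0,\\
2\mu p_i\ip{X'}\xi&\equiv2Zp_i\bigl(p_i-(\gamma-1)q_i\bigr).
\end{align*}
The terms which are quadratic in $(p_i,q_i)$, including $-Zp_i^2$, add up to $Z$ times
\[
(\gamma-1)^2q_i^2-\Bigl(4\gamma-\frac2\gamma\Bigr)p_iq_i-p_i^2
=(\gamma-1)^2q_i^2+\Bigl(3-\frac2{\gamma^2}\Bigr)p_i^2+O(\calE_i),
\]
where we used \eqref{pq}. The coefficient of $p_i^2$ is positive. Altogether
\[
0\ge\mu_2Y_{ii}-\mu_1\kappa_i-(\nabla_{X^\top}h)_{ii}
+Z\bigl\{\kappa_i^2+(\gamma-1)^2q_i^2+\lambda\tilde\chi_{;ii}-C_0-C\calE_i\bigr\}.
\]
The good sign of $\kappa_i^2$ here is due to the Lorentzian signature. Since $\gamma-1\ge C^{-1}$, we have $C\calE_i\le1+\kappa_i^2+\frac12(\gamma-1)^2q_i^2$ if $\beta$ and $s_1$ are small. Thus
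\begin{equation}\label{each}
0\ge\mu_2Y_{ii}-\mu_1\kappa_i-(\nabla_{X^\top}h)_{ii}
+Z\bigl\{\tfrac12(\gamma-1)^2q_i^2+\lambda\tilde\chi_{;ii}-C_0-1\bigr\}.
\end{equation}

\emph{Step 4: Conclusion.} Multiply \eqref{each} by $F_i$, evaluated at $z$, and sum over $i$. We have $\sum_iF_i\kappa_i=F\le c_2$, and $\sum_iF_i(\nabla_{X^\top}h)_{ii}\le C$ by \eqref{time}. Lemma \ref{evineq}(ii) and the choice of $\lambda$ give $\sum_iF_i(\lambda\tilde\chi_{;ii}-C_0-1)\ge-C$. Hence
\[
F^{ij}(A)\,(Y+Te\otimes e)_{ij}\le C,\qquad\text{where }\ T=\frac{(\gamma-1)^2Z}{2\mu_2s^2}\ge\frac1{Cs}.
\]
By \eqref{garding}, $F(Y+Te\otimes e)\le C$. Now Lemma \ref{rankone}, \eqref{Y} and \eqref{Yee} imply
\[
\frac1{Cs}\le T\le C\bigl(1+Y(e,e)^+\bigr)\le C\,\frac{\beta+s}s .
\]
This is impossible if $\beta$ and $s_1$ are small enough.
\end{proof}

The estimate just proved is one-sided. The other side comes from $H>0$.

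\begin{Corollary}\label{field}
For every $\eps>0$ there is a vector field $V$ as in Lemma \ref{evineq}(iii) such that
\[
1\le-\ip\nu V\le1+\eps\qquad\text{on }M_t,\quad 0\le t<T^*.
\]
The bounds for $V$ and its derivatives depend only on $\eps$, the data and, for non-stationary solutions, $M_0$.
\end{Corollary}

\begin{proof}
Fix a finite atlas of $\calS_0$ and a subordinate partition of unity $(\omega_j)$. Let $\delta$ be small. In this proof $C$ does not depend on $\delta$. Fix $t$ and a point $x$ in the support of $\omega_j$, and let $\ell$ be the affine function tangent to $u(t,\cdot)$ at $x$ in the $j$-th chart. By \eqref{graph} and \eqref{Xcoord},
\[
Z=-e^\psi\tilde v\,\bigl(u(x')-\ell(x')\bigr)+O(|x'-x|^2).
\]
So Proposition \ref{twopoint} provides a radius $0<r\le\delta$, independent of $t$ and $x$, such that
\[
w:=u-\ell+C\delta r\ge0\qquad\text{in }B_r(x).
\]
Since $H>0$, \eqref{graph} gives $g^{ij}w_{,ij}\le C$, and this operator is uniformly elliptic because $\tilde v\le v_0$. The weak Harnack inequality \cite[Theorem 9.22]{GT} yields
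\[
\Bigl(r^{-n}\int_{B_{r/2}(x)}w^{p}\Bigr)^{1/p}\le C\bigl(w(x)+r^2\bigr)\le C\delta r
\]
with some $p>0$ depending only on the data. The function $w$ is uniformly Lipschitz. If it takes the value $\eta r$ at a point of $B_{r/4}(x)$, then $\eta\le C$, and $w\ge\eta r/2$ on a ball of radius $\eta r/C$ contained in $B_{r/2}(x)$. Hence $\eta^{n+p}\le C\delta^p$. With $\varsigma=p/(n+p)$ we conclude that
\[
|u-\ell|\le C\delta^\varsigma r\qquad\text{in }B_{r/4}(x).
\]

Let $u^j$ be the spatial mollification of $u$ at scale $r/4$ in the $j$-th chart. The last estimate gives $|Du^j(x)-Du(x)|\le C\delta^\varsigma$. Thus the time dependent one-form $\pi=\sum_j\omega_j\,du^j$ on $\calS_0$ satisfies $|\pi-du|\le C\delta^\varsigma$. Its spatial derivatives are bounded in terms of $r$. So is $\partial_t\pi$, because $\partial_tu$ is bounded by \eqref{scalar}. For small $\delta$ the form $dx^0-\pi$ is uniformly timelike at the points of $M_t$. Let $V$ be its normalized metric dual. As $\nu$ is the normalized metric dual of $dx^0-du$, we have $|V-\nu|\le C\delta^\varsigma$. It remains to choose $\delta$ small.
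\end{proof}

\section{Curvature estimates}\label{sec:curv}

\begin{proof}[Proof of Theorem \ref{curv}]
Since $|\kappa_i|\le n\kappa_n$, it suffices to bound $\kappa_n$. Let $\eps>0$ be small, let $V$ be given by Corollary \ref{field}, and let $\hat v=-\ip\nu V\in[1,1+\eps]$. On this interval the function $\phi(\hat v)=-\frac12\log(1+2\eps-\hat v)$ satisfies
\[
\frac1{4\eps}\le\phi'\le\frac1{2\eps},\qquad \phi''=2\phi'^2 .
\]
With a constant $\lambda>0$ consider
\[
w=\log\kappa_n+\phi(\hat v)+\lambda\chi .
\]
Suppose that the maximum of $w$ over a compact time interval starting at $0$ is attained at a positive time, at a point where $\kappa_n\ge1$. For a stationary solution we take the maximum over the hypersurface. We have to bound $\kappa_n$ at this point.

We replace $\chi$ by a support function. We choose normal coordinates in which $h$ is diagonal, and replace $\kappa_n$ by $h_{nn}/g_{nn}$. As usual, this function touches $\kappa_n$ from below and has at the given point the derivatives of the tensor component $h^n_n$. Write $a_i=\Phi'F_i$. Below, $C$ is independent of $\eps$ and $\lambda$, and $C_\eps$ is independent of $\lambda$. By Lemma \ref{evineq},
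\begin{equation}\label{Lw}
\begin{split}
0\le\calL w\le{}&C\kappa_n-\frac E{8\eps}+(C_\eps-c_0\lambda)\calT+C\lambda\\
&+\frac{\Phi'}{\kappa_n}F^{kl,rs}h_{kl;n}h_{rs;n}+\sum_ia_i\Bigl(\frac{h_{nn;i}^2}{\kappa_n^2}-\phi''\hat v_{;i}^2\Bigr).
\end{split}
\end{equation}
Let $J$ be the set of indices $i$ with $F_i>5F_n$ and $\kappa_i\ge-\kappa_n/4$.

\emph{Case 1: $i\notin J$.} Then $a_i\le5a_n$ or $\kappa_i^2\ge\kappa_n^2/16$, and in either case $a_i\le16E/\kappa_n^2$. From $w_{;i}=0$ we get $h_{nn;i}^2/\kappa_n^2\le2\phi'^2\hat v_{;i}^2+C\lambda^2$. Hence
\[
a_i\Bigl(\frac{h_{nn;i}^2}{\kappa_n^2}-\phi''\hat v_{;i}^2\Bigr)\le\frac{C\lambda^2E}{\kappa_n^2}.
\]

\emph{Case 2: $i\in J$.} Then $0<\kappa_n-\kappa_i\le\frac54\kappa_n$ and $F_i-F_n\ge\frac45F_i$. By the Codazzi equation $h_{nn;i}^2\le\frac{32}{25}h_{ni;n}^2+C$. So \eqref{second} gives
\[
\frac{\Phi'}{\kappa_n}F^{kl,rs}h_{kl;n}h_{rs;n}\le-\frac{32}{25}\sum_{i\in J}a_i\frac{h_{ni;n}^2}{\kappa_n^2}
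\le-\sum_{i\in J}a_i\frac{h_{nn;i}^2}{\kappa_n^2}+C\calT .
\]

Inserting both estimates in \eqref{Lw}, we arrive at
\[
0\le C\kappa_n-\frac E{8\eps}+\frac{C\lambda^2E}{\kappa_n^2}+(C_\eps-c_0\lambda)\calT+C\lambda .
\]
By \eqref{Elower}, $\kappa_n\le CE$. We first fix $\eps$ so small that the first term is at most $E/(16\eps)$, and then we put $\lambda=C_\eps/c_0$. Now either $\kappa_n^2\le32\eps C\lambda^2$, or $E\le32\eps C\lambda$. In both cases $\kappa_n$ is bounded.
\end{proof}

\section{Higher order estimates}

We return to the setting of Theorem \ref{main}. By Lemma \ref{Fbounds} and Propositions \ref{height}, \ref{gradient} and \ref{chi}, the hypotheses of Theorem \ref{curv} hold on $[0,T^*)$. Thus $u$ is bounded in $C^2(\calS_0)$. Since $F\ge c_1$ and $F$ vanishes on $\partial\Gamma$, the second fundamental forms, written in orthonormal frames, stay in a compact set $\mathcal C\subset\bfS_\Gamma$. From here on we can argue as in \cite[Section 7]{Mak}, where the method is attributed to \cite{McCoy}.

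\begin{Proposition}\label{higher}
We have $T^*=\infty$, and $\sup_{t\ge t_1}\|u(t,\cdot)\|_{C^{m+2,\alpha}(\calS_0)}<\infty$ for every $t_1>0$.
\end{Proposition}

\begin{proof}
All estimates in this proof are interior in time, and so they are uniform on $[t_1,T^*)$. In coordinates of $\calS_0$, \eqref{evPhi} is a linear, uniformly parabolic equation for $\Phi$ with bounded coefficients and bounded right-hand side. The Krylov--Safonov estimate \cite[Chapter VII]{Lie} bounds $\Phi$, and hence $F$, in a parabolic H\"older norm.

The operator $\tilde F(B)=\min_{A\in\mathcal C}F^{ij}(A)B_{ij}$ is concave and uniformly elliptic on all symmetric matrices. By \eqref{garding} it agrees with $F$ on $\mathcal C$. In view of \eqref{graph}, for fixed $t$ the function $-u(t,\cdot)$ therefore solves a concave, uniformly elliptic equation with Lipschitz coefficients and H\"older continuous right-hand side. By \cite[Theorems 6.6 and 8.1]{CC}, $u(t,\cdot)$ is uniformly bounded in $C^{2,\beta}$ for some $\beta>0$.

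As $\partial_tu$ is bounded, interpolation shows that $Du$ and $D^2u$ are uniformly H\"older continuous in $t$. The same is then true of $f$. Now we differentiate \eqref{scalar} up to $m$ times in space, using difference quotients. No derivative falls on $f$, and the linear Schauder estimates give the bound in $C^{m+2,\alpha}$.

If $T^*$ were finite, $u(t,\cdot)$ would converge in $C^{m+2}$ as $t\to T^*$ to a spacelike, admissible graph of class $C^{m+2,\alpha}$. The solution could then be continued by short time existence.
\end{proof}

\section{Convergence and stability}

\begin{proof}[Proof of Theorem \ref{main}]
Existence, uniqueness and the preserved quantities have been dealt with. By Lemma \ref{Fbounds} and \eqref{scalar}, $|\partial_tu|\le Ce^{-\delta_0t}$. So $u(t,\cdot)$ converges exponentially in $C^0$ to a function $u_\infty$. By Proposition \ref{higher}, $u_\infty\in C^{m+2,\alpha}$, and interpolation between $C^0$ and $C^{m+2,\alpha}$ gives exponential convergence in $C^{m+2}$. For smooth data this holds for every $m$.

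The bounds for $\tilde v$ and for the principal curvatures pass to the limit, so $M_\infty=\graph u_\infty$ is spacelike and admissible. By Lemma \ref{Fbounds}, $F$ equals the constant $c_\infty=\lim\Phi^{-1}(f_l)$ on $M_\infty$. Strict stability means that
\[
\int_{M_\infty}F^{ij}\eta_i\eta_j+\int_{M_\infty}F^{ij}\bigl\{h_{ik}h^k_j+\bar R_\nu(x_i,x_j)\bigr\}\eta^2>0
\]
for all $0\not\equiv\eta\in C^2(M_\infty)$, see \cite[Section 9]{Mak}. This follows from \eqref{garding}, \eqref{Elower} and the $\Gamma$-convergence condition.
\end{proof}

By Lemma \ref{comparison}, $M_\infty$ is the only compact, connected, spacelike, admissible hypersurface with $F=c_\infty$.

\section{Examples}\label{sec:ex}

In both examples the slices $\{x^0=\mathrm{const}\}$ have constant $\si_k$-curvature, and every positive value occurs. So Assumption \ref{barriers} holds for every admissible $M_0$, and the flow converges to a slice.

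\begin{Example}
Let $2\le k<n$. Let $(\Sigma,\si)$ be a closed hyperbolic manifold of dimension $k$, let $\mathbb T^{n-k}$ be a flat torus, and let
\[
N=(-\infty,0)\times\Sigma\times\mathbb T^{n-k},\qquad d\bar s^2=-(dx^0)^2+(x^0)^2\si+g_{\mathbb T}.
\]
This spacetime is flat. A slice has the principal curvature $|x^0|^{-1}$ with multiplicity $k$, and the others vanish. It is therefore admissible, with $\si_k=|x^0|^{-1}$. By Lemma \ref{comparison}, the region between any pair of barriers contains a slice, and hence a closed spacelike geodesic of $N$. Thus it carries no strictly convex function.
\end{Example}

\begin{Example}
Let $(\calS_0,\si)$ be a closed complex hyperbolic manifold of real dimension $n\ge4$, scaled so that its sectional curvatures fill the interval $[-4b,-b]$. Let
\[
N=(-\infty,0)\times\calS_0,\qquad d\bar s^2=-(dx^0)^2+(x^0)^2\si .
\]
The slices are umbilic with $\kappa_i=|x^0|^{-1}$. If $V$ makes the hyperbolic angle $\theta$ with $\partial_0$, the eigenvalues of $\bar R_V$ are
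\[
(x^0)^{-2}\sinh^2\theta\cdot(0,\,1-4b,\,1-b,\dots,1-b).
\]
Let $2\le k\le n-2$. For $b=\frac14$ the vector in brackets lies in the open cone $\Gamma_k$. So for $b$ slightly larger than $\frac14$ the $\Gamma_k$-convergence condition holds, although the timelike sectional curvatures take both signs.
\end{Example}

\end{document}
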